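\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\renewcommand{\mod}{\opname{mod}\nolimits}
\newcommand{\per}{\opname{per}\nolimits}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\RHom}{\opname{RHom}}
\newcommand{\sg}{\opname{sg}}
\newcommand{\Spec}{\opname{Spec}}
\newcommand{\Kos}{\opname{Kos}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\iso}{\xrightarrow{_\sim}}
\newcommand{\ten}{\otimes}
\newcommand{\lten}{\otimes^{L}}
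\newcommand{\ca}{{\mathscr A}}
\newcommand{\cd}{{\mathscr D}}
\newcommand{\ci}{{\mathscr I}}
\newcommand{\cj}{{\mathscr J}}
\newcommand{\cm}{{\mathscr M}}
\newcommand{\co}{{\mathscr O}}
\newcommand{\cs}{{\mathscr S}}
\newcommand{\cu}{{\mathscr U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\up}{\prod\nolimits_{\cu}}
\renewcommand{\phi}{\varphi}

\begin{document}


\title[Gorenstein singularities with a given singularity category]{Finiteness of Gorenstein singularities\\ with a given singularity category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex isolated Gorenstein singularity, of arbitrary
dimension and codimension, is determined up to finitely many
possibilities by its dimension and its dg singularity category.
It suffices to know the dimension and the $B_\infty$-algebra of
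Hochschild cochains on this category. The proof recovers the local ring
as the zeroth cohomology of a twist of this $B_\infty$-algebra.
Over $\Q$, we exhibit two non isomorphic isolated Gorenstein threefold
singularities with quasi-equivalent dg singularity categories.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $0$. By a {\em singularity}, we mean
a commutative complete local noetherian $k$-algebra $R$ with residue field
$k$ which is not regular. It is {\em isolated} if its localizations at
non maximal primes are regular. Following Buchweitz \cite{Buchweitz86} and
Orlov \cite{Orlov04}, one associates with $R$ the {\em singularity category}
\[
\sg(R)=\cd^b(\mod R)/\per(R).
\]
We write $\sg_{dg}(R)$ for its canonical differential graded (=dg)
enhancement. For a dg category $\ca$, we write $C(\ca)$ for the Hochschild
cochain complex. It is a $B_\infty$-algebra \cite{GetzlerJones94}, whose
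isomorphism class in the homotopy category of $B_\infty$-algebras is a
Morita invariant of $\ca$ by \cite{Keller03}.

To what extent does $\sg_{dg}(R)$ determine $R$? Suppose that $k=\C$.
Kn\"orrer periodicity \cite{Knoerrer87} shows that the dimension of a
hypersurface is not determined. Hua--Keller \cite{HuaKeller18, Keller18}
proved that an isolated hypersurface singularity is determined once its
dimension is known. Kalck \cite{Kalck21} deduced that Kn\"orrer periodicity
accounts for all coincidences involving such a hypersurface. He also showed
that for the other isolated Gorenstein singularities, the category does
determine the dimension. In higher codimension, it is moreover known to detect
complete intersections and their codimension \cite{Puthenpurakal21}, as
well as the dimension of the singular locus \cite{LiuZeng24}.

The proof of Hua--Keller has two steps. First, Keller's comparison theorem
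\cite{Keller18} for singular Hochschild cohomology identifies
$HH^0(\sg_{dg}(R))$ with the Tyurina algebra. Then one applies the
Mather--Yau theorem \cite{MatherYau82}. This theorem and its extension by
Gaffney--Hauser \cite{GaffneyHauser85} are proved by joining two systems of
equations by a straight line. For a Gorenstein ring which is not a complete
intersection, such a line need not be a flat family. Our main result applies
to all isolated Gorenstein singularities.

\begin{theorem} \label{thm:main} Suppose that $k=\C$.
\begin{itemize}
\item[a)] Let $d\geq 0$ be an integer and $H$ a $B_\infty$-algebra. Up to
isomorphism, there are only finitely many isolated Gorenstein singularities
$S$ of dimension $d$ such that $C(\sg_{dg}(S))$ is isomorphic to $H$ in the
homotopy category of $B_\infty$-algebras.
\item[b)] Let $R$ be an isolated Gorenstein singularity which is not a
hypersurface. Up to isomorphism, there are only finitely many commutative
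complete local noetherian $\C$-algebras $S$ such that $\sg_{dg}(S)$ is
quasi-equivalent to $\sg_{dg}(R)$.
\end{itemize}
\end{theorem}

Thus, modulo Kn\"orrer periodicity, every isolated Gorenstein singularity has
only finitely many `singular Fourier--Mukai partners'. The corresponding
statement for derived categories of smooth projective varieties was
conjectured by Kawamata and is false: the set of partners is countable
\cite{AnelToen09} but may be infinite \cite{Lesieutre15}.

The theorem applies to the reconstruction problem which motivated
\cite{HuaKeller18}. Let $R$ be an isolated Gorenstein singularity and $M$ a
maximal Cohen--Macaulay module such that the endomorphism algebra of
$R\oplus M$ has finite global dimension. Its dg quotient by the idempotent
corresponding to $R$ is the {\em derived contraction algebra} $\Gamma$. The
singularity category is the dg quotient of $\per(\Gamma)$ by the dg modules
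with finite-dimensional total cohomology, cf.\ \cite{KalckYang16}. Hence,
in each dimension, $\Gamma$ determines $R$ up to finitely many possibilities.

In the proof, the role of the Mather--Yau theorem is played by the following
formula. It produces the whole local ring rather than an artinian quotient.
The precise setting is given in \ref{ss:sequence}.

\begin{theorem} \label{thm:twist}
Let $R$ be an isolated Gorenstein singularity and $A$ a finitely generated
model of $R$ with minimal generators $x_1,\ldots,x_n$ of the maximal ideal.
View the $x_j$ as Hochschild $0$-cocycles of $\sg_{dg}(A)$ and let
$\tau_1,\ldots,\tau_n$ be variables of degree $2$. Then we have an algebra
isomorphism
\[
R \iso H^0\Big(C(\sg_{dg}(A))[[\tau_1,\ldots,\tau_n]],\;
\delta+\sum_j \tau_j\,[x_j,-]\Big),
\]
where $\delta$ is the Hochschild differential and $[-,-]$ the Gerstenhaber
bracket.
\end{theorem}

So each singularity in part a) of Theorem~\ref{thm:main} is obtained from $H$
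by twisting with a Maurer--Cartan element. Since $H$ has finite-dimensional
cohomology in each degree, an infinite sequence of such elements has a limit
defined over an extension field of $k$. We differentiate this limit along the
derivations of the field. An infinitesimal Torelli theorem
(Lemma~\ref{lemma:torelli}) then shows that the corresponding singularity
does not move.

We do not know whether, over $\C$, the finite set in part b) can have more
than one element. Over other fields, uniqueness fails.

\begin{theorem} \label{thm:example}
Let $X$ be a Severi--Brauer surface over $k$ without rational points and $X'$
its dual. Let $R$ and $R'$ be the completions of their anticanonical rings.
Then $R$ and $R'$ are non isomorphic isolated Gorenstein singularities of
dimension $3$ and embedding dimension $10$, and the dg categories
$\sg_{dg}(R)$ and $\sg_{dg}(R')$ are quasi-equivalent.
\end{theorem}

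These rings become isomorphic over $\overline{k}$. Thus, no procedure for
reconstructing Gorenstein singularities from their dg singularity categories
can be compatible with Galois descent.

We study the Hochschild complex and prove Theorem~\ref{thm:twist} in
section~\ref{s:twist}. Sections~\ref{s:main} and~\ref{s:example} contain the
proofs of Theorems~\ref{thm:main} and~\ref{thm:example}.

\section{The Hochschild complex and its twists}
\label{s:twist}

\subsection{An exact sequence} \label{ss:sequence}
Let $R$ be an isolated Cohen--Macaulay singularity of dimension $d$ and
embedding dimension $n$. Notice that $n>d$. A {\em model} of $R$ is a finitely
generated commutative $k$-algebra $A$ of pure dimension $d$ with elements
$x_1,\ldots,x_n$ such that
\begin{itemize}
\item[--] the $x_j$ generate a maximal ideal $\fm$ and the completion
$\wh{A}$ at $\fm$ is isomorphic to $R$;
\item[--] the scheme $U=\Spec(A)\setminus\{\fm\}$ is smooth and the $dx_j$
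generate $\Omega^1_A$.
\end{itemize}
Models exist by Theorem~3.8 of \cite{Artin69}. In this section, we assume that
$R$ is Gorenstein and fix a model. Completion induces a Morita equivalence
$\sg_{dg}(A)\to\sg_{dg}(R)$, cf.\ the appendix to \cite{KMV11}. So
$C(\sg_{dg}(A))$ and $C(\sg_{dg}(R))$ are isomorphic in the homotopy category
of $B_\infty$-algebras.

Let $\cm$ be the dg category of right bounded complexes of finitely generated
projective $A$-modules with bounded homology. The morphisms with only finitely
many non zero components form a dg ideal
\[
\ci(X,Y)=Y\ten_A X^\vee, \quad\mbox{where } X^\vee=\Hom_A(X,A).
\]
The projection from $\cm$ to the $A$-linear dg category $\cs=\cm/\ci$ is a dg
quotient by the perfect complexes, cf.\ section~4 of \cite{ChenWang23}. We use
$\cs$ as our version of $\sg_{dg}(A)$.

Let $E\subset C(\cm)$ consist of the cochains whose value lies in $\ci$
whenever one of the arguments does. It is stable under the differential, the
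cup product and the braces. Put $T=C(\cm,\ci)$. We have an exact sequence
\begin{equation} \label{eq:sequence}
0 \to T \to E \to C(\cs) \to 0 ,
\end{equation}
which maps to the exact sequence $0\to T\to C(\cm)\to C(\cm,\cs)\to 0$.
Since $\cm\to\cs$ is a localization, the map $C(\cs)\to C(\cm,\cs)$ is a
quasi-isomorphism, cf.\ Proposition~3.10 of \cite{Keller11}. So is the
restriction $C(\cm)\to C(A)$, by Theorem~4.4.1 of \cite{LowenVandenBergh05}.
Thus, we have morphisms of $B_\infty$-algebras
\[
C(A) \xleftarrow{\ \sim\ } E \longrightarrow C(\cs),
\]
of which the first is a quasi-isomorphism. The elements of $A$ define
$0$-cocycles in all three.

Let $\Lambda$ be the exterior algebra on generators $\iota_1,\ldots,\iota_n$
of degree $-1$. If $\ca$ is an $A$-linear dg category and $N$ a $k$-linear
$\ca$-bimodule, we let $\iota_j$ act on $C(\ca,N)$ by the signed sum of all
insertions of $x_j$ among the arguments. For $N=\ca$, this is the bracket
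$[x_j,-]$. The operators $\iota_j$ anticommute. Since $x_j$ is central in
$\ca$, the commutator $[\delta,\iota_j]$ is, up to sign, the difference
between the left and right actions of $x_j$ on $N$. In particular,
\eqref{eq:sequence} is a sequence of dg $A\ten\Lambda$-modules and
$E\to C(A)$ is $A\ten\Lambda$-linear.

Part a) of the following lemma is a variant of the main result of
\cite{Keller18}. In part b), we keep track of the action of $\Lambda$.
We put $A^e=A\ten_k A$.

\begin{lemma} \label{lemma:kernel}
\begin{itemize}
\item[a)] There is an invertible $A$-module $L$ such that $T$ is isomorphic
to $(L\lten_{A^e}A)[-d]$ in $\cd(A)$. The morphism $T\to C(A)$ is a
quasi-isomorphism over $U$.
\item[b)] The cohomology of $T\lten_A k$ is a free $\Lambda$-module and
vanishes in degrees $>d$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the $\cm$-bimodule $\cj(X,Y)=Y\ten_k X^\vee$. The complex
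$W=C(\cm,\cj)$ is a dg module over the Koszul algebra $G=A^e\ten\Lambda$ on
the elements $x_j\ten 1-1\ten x_j$. Since $A$ is Gorenstein, $Y^\vee$ has
bounded homology and $Y$ is its derived dual. Hence the canonical morphism
\[
\cj(X,Y)\to \RHom_{A^e}(Y^\vee\ten_k X,A^e)
\]
is invertible. This means that $\cj$ is the image of $A^e$ under the right
adjoint of the restriction from $\cm$-bimodules to $A$-bimodules. Therefore,
the restriction $W\to C(A,A^e)$ is a quasi-isomorphism. Now $A$ is a
Gorenstein quotient of codimension $d$ of the Gorenstein ring $A^e$. So the
cohomology of $W$ is an invertible $A$-module $L$ in degree $d$. As $G$ is
concentrated in degrees $\leq 0$, truncation shows that $W\simeq L[-d]$
in $\cd(G)$.

The dg category $\cm$ is smooth by Theorem~B of \cite{ELS18}. Thus, the
functor $C(\cm,-)$ preserves coproducts in the derived category of bimodules,
and so it commutes with $-\lten_{A^e}A$. Moreover, we have
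$\cj\lten_{A^e}A\iso\ci$. Therefore, if $W'\to W$ is a semi-free resolution
over $G$, the natural map
\[
W'\ten_{A^e}A \to C(\cm,\ci)=T
\]
is a quasi-isomorphism of dg $A\ten\Lambda$-modules. Its composition with
$T\to C(A)$ is the canonical morphism
$\RHom_{A^e}(A,A^e)\lten_{A^e}A\to\RHom_{A^e}(A,A)$. This is invertible
wherever $A$ is perfect over $A^e$, in particular over $U$. We have proved a).

For b), we tensor $W'$ with $k$ successively over the two factors of $A^e$.
Let $\Kos$ be the Koszul algebra of $A$ on $x_1,\ldots,x_n$. The first tensor
product is a semi-free resolution of $k[-d]$ over $\Kos$. The second one is
therefore $(k\lten_{\Kos}\Lambda)[-d]$. Since the $x_j$ generate $\fm A_\fm$
minimally, we may compute it using the acyclic closure of $k$ over $A_\fm$,
which is obtained from $\Kos_\fm$ by adjoining variables. By Gulliksen's
theorem \cite{Gulliksen68}, its differential vanishes modulo $\fm$. So the
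result is a free $\Lambda$-module with zero differential in degrees $\leq d$.
\end{proof}

Let $\mathbb{L}$ be the cotangent complex of $A$. In characteristic $0$, we
have Quillen's decomposition \cite{Quillen70} of $A\lten_{A^e}A$ in $\cd(A)$.
It yields
\begin{equation} \label{eq:hodge}
T\simeq \bigoplus_{p\geq 0} L\ten_A \textstyle\bigwedge^p\mathbb{L}\,[p-d].
\end{equation}

\begin{lemma} \label{lemma:torelli}
\begin{itemize}
\item[a)] Each $HH^j(\cs)$ is an $A$-module of finite length supported at
$\fm$. The length of $\Omega^{d+1}_A$ is at most $\dim HH^{-2}(\cs)$.
\item[b)] The map $HH^2(A)\to HH^2(\cs)$ is injective on the classes killed by
a power of $\fm$.
\end{itemize}
\end{lemma}

\begin{proof}
The complexes $T$ and $C(A)$ have finitely generated cohomology modules and
agree over $U$. This gives the first claim in a). Since $C(A)$ vanishes in
negative degrees, we have $HH^{-2}(\cs)\iso H^{-1}(T)$. By \eqref{eq:hodge},
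this module has the direct summand $L\ten_A\Omega^{d+1}_A$.

For b), let $\alpha\in H^2(T)$ be a class whose image in $HH^2(A)$ is killed
by a power of $\fm$. We have to show that this image vanishes. By
Lemma~\ref{lemma:kernel}, the class $\alpha$ itself is killed by a power of
$\fm$. If $d\leq 1$, then $H^2(T)=0$. If $d=2$, then $H^2(T)=L$ has no
$\fm$-torsion. So suppose that $d\geq 3$.

The components $\alpha_p$ of $\alpha$ in \eqref{eq:hodge} vanish for $p>d-2$.
The restriction of $\alpha_p$ to $U$ lies in
$H^{p+2-d}(U,L\ten\Omega^p_U)$. This group is zero if $p<d-2$. For $p=d-2$,
the restriction is a section all of whose germs vanish. Hence $\alpha$ maps
to zero in the hypercohomology $H^2(U,T)$ and comes from the local cohomology
$H^2_\fm(T)$. Its image in $HH^2(A)$ therefore comes from $H^2_\fm(C(A))$.
This group vanishes, because $C(A)$ is quasi-isomorphic to a complex of free
modules in degrees $\geq 0$ and $A_\fm$ has depth at least $3$.
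\end{proof}

\subsection{Twists} \label{ss:twists}
A $B_\infty$-structure on a graded space $H$ is a structure of dg bialgebra on
the tensor coalgebra on $H[1]$. Let $D$ be its differential. The primitive
elements form the dg Lie algebra $H[1]$. Let $H[[\tau]]$ be the graded space
of power series in $\tau_1,\ldots,\tau_n$ with coefficients in $H$. By a
{\em Maurer--Cartan element}, we mean a series $\gamma\in H[[\tau]]$ of degree
$2$ without constant term such that $D\gamma+\frac12[\gamma,\gamma]=0$.
Replacing $D$ with $D+[\gamma,-]$, where the commutator is taken in the
bialgebra, we get a new $B_\infty$-structure on $H[[\tau]]$. We denote it by
$H_\gamma$. In particular, $H^0(H_\gamma)$ is an associative algebra. We will
use the following standard facts.
\begin{itemize}
\item[1)] If $\eta\in H[[\tau]]$ is of degree $1$ without constant term, then
conjugation by $e^\eta$ is an isomorphism from $H_\gamma$ to the twist by the
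gauge transform $e^\eta\cdot\gamma$. It is the identity modulo $\tau$.
\item[2)] A quasi-isomorphism $f:H\to H'$ induces quasi-isomorphisms
$H_\gamma\to H'_{f(\gamma)}$, because the $\tau$-adic filtrations are
complete. Each Maurer--Cartan element of $H'$ is gauge equivalent to some
$f(\gamma)$, by the Goldman--Millson theorem in the form of
\cite{DolgushevRogers15}.
\item[3)] Let $\eps$ be a variable of degree $0$ with $\eps^2=0$. If $\zeta$
is a $2$-cocycle of $H_\gamma$, we can twist further by $\eps\zeta$ to obtain
$H[\eps]_{\gamma+\eps\zeta}$. Cohomologous cocycles yield twists which are
isomorphic by a conjugation reducing to the identity modulo $\eps$.
\end{itemize}

The element $\gamma_0=\sum_j\tau_jx_j$ is a Maurer--Cartan element of $C(A)$,
$E$ and $C(\cs)$. Twisting by $\gamma_0$ leaves the cup product unchanged and
adds $\sum_j\tau_j\iota_j$ to the differential. More generally, for any dg
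$\Lambda$-module $N$, we endow $N[[\tau]]$ with the differential
$\delta+\sum_j\tau_j\iota_j$. This is the usual Koszul duality functor, cf.\
\cite{Preygel11} for its use in the study of singularity categories. It is
exact and preserves quasi-isomorphisms.

We write $\wh{X}$ for the derived $\fm$-adic completion of a complex $X$ of
$A$-modules and refer to \cite{Stacks} for its properties. It has finite
cohomological amplitude, agrees with the usual completion on finitely
generated modules, and satisfies $X\ten_A\Kos\iso\wh{X}\ten_A\Kos$.

\begin{lemma} \label{lemma:completion}
Let $A$ be any commutative noetherian algebra over a field with a maximal
ideal $\fm=(x_1,\ldots,x_n)$. Let $0\to T\to E\to C\to 0$ be an exact sequence
of dg $A\ten\Lambda$-modules. Suppose that each $H^j(C)$ is killed by a power
of $\fm$, and that the cohomology of $T\lten_A A/\fm$ is free over
$A/\fm\ten\Lambda$ and vanishes in degrees $\geq n$. Then $C[[\tau]]$ is
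derived complete and the induced maps
\[
H^j\big(\wh{E[[\tau]]}\big)\to H^j(C[[\tau]])
\]
are bijective for all $j\geq 0$.
\end{lemma}

\begin{proof}
The complex $C[[\tau]]$ is the homotopy limit of its quotients by the powers
of $(\tau)$. Each of their cohomology modules is killed by a power of $\fm$.
So $C[[\tau]]$ is derived complete. It remains to show that the completion $X$
of $T[[\tau]]$ has no cohomology in degrees $\geq 0$.

By assumption, $N=T\lten_A A/\fm$ is quasi-isomorphic to $\Lambda\ten V$ for a
graded vector space $V$ in degrees $<n$. The complex $(\Lambda\ten V)[[\tau]]$
is the product of the tensor products of $V$ with the strands of the Koszul
complex on $\tau_1,\ldots,\tau_n$. So its cohomology is $\Lambda^n\ten V$,
which lies in negative degrees. In $\cd(A)$, the complex $\Kos$ is a finite
extension of objects $(A/\fm)[j]$, $j\geq 0$. It follows that
\[
X\ten_A\Kos\simeq (T\ten_A\Kos)[[\tau]]
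\]
has its cohomology in negative degrees.

Let $X_l$ be the tensor product of $X$ with the Koszul complex on
$x_1,\ldots,x_l$. Then $H^j(X_{l-1})/x_lH^j(X_{l-1})$ embeds into $H^j(X_l)$.
A derived complete module on which $x_l$ acts surjectively is zero. The claim
follows by descending induction on $l$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twist}}
Since $d<n$, Lemmas~\ref{lemma:kernel} and~\ref{lemma:torelli} allow us to
apply Lemma~\ref{lemma:completion} to the sequence \eqref{eq:sequence}. The
complex $E[[\tau]]$ is quasi-isomorphic to $C(A)[[\tau]]$. In the latter, only
finitely many monomials in $\tau$ occur in each degree. So its cohomology
modules are finitely generated, and the zeroth one is $A$. Hence the algebra
morphism $A\to H^0(C(\cs)[[\tau]])$ identifies with the completion map
$A\to\wh{A}$ as a map of $A$-modules. The product on the target is
$A$-bilinear, hence continuous, and so it is that of $\wh{A}$. \qed

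\section{Proof of Theorem~\ref{thm:main}}
\label{s:main}

Let $k=\C$. By Corollary~2.5 of \cite{Kalck21}, an algebra $S$ as in part b)
is an isolated Gorenstein singularity with residue field $\C$ and has the same
dimension as $R$. So b) follows from a).

We need a finite determinacy statement with a uniform bound. The proof is
Newton's method, in the form used by Elkik \cite{Elkik73}. Let
$A=k[X_1,\ldots,X_p]/(f)$, where $f=(f_1,\ldots,f_q)$ vanishes at the origin,
and let $\fm$ be the ideal of the origin. Let $\fh\subset k[X]$ be the ideal
of the polynomials $h$ for which there are $g_1,\ldots,g_p\in(f)$ with
\[
hf_a\equiv\sum_j g_j\,\frac{\del f_a}{\del X_j} \quad\mbox{modulo } (f)^2,
\qquad 1\leq a\leq q.
\]
It contains $(f)$. At a smooth point of $\Spec(A)$, the map
$(f)/(f)^2\to A^p$ is locally split injective. Hence, if $A$ is smooth away
from $\fm$, then $\fh$ contains a power of $(X)$.

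\begin{lemma} \label{lemma:determinacy}
Let $r\geq 1$. Suppose that $(X)^r\subset\fh$ and that
$\fm^r\wh{A}\subset(z_1,\ldots,z_d)$ for certain $z_l\in\fm\wh{A}$. Put
$N=3(d+1)r(r+1)$. If $(S,\fn)$ is a Cohen--Macaulay singularity of dimension
$d$ with $S/\fn^N\cong A/\fm^N$, then $S\cong\wh{A}$.
\end{lemma}

\begin{proof}
Lift the images of $X$ and $z$ in $S/\fn^N$ to tuples $a$ and $z'$ in $S$. By
Nakayama's lemma, we have $\fn^r\subset(z')$. So the elements
$y_l=(z'_l)^{r+1}$ form a regular sequence, and the components of $f(a)$ lie
in $\fn^N\subset(y_1^3,\ldots,y_d^3)$. We will only modify $a$ by elements of
$\fn^{r+1}$. Its components will therefore always generate $\fn$, and the
ideal generated by $\fh(a)$ will always contain the $y_l$.

Suppose that $f(a)$ vanishes modulo $(y_l^3,\ldots,y_d^3)$. The element
$y=y_l$ is a non zero divisor in $\overline{S}=S/(y_{l+1}^3,\ldots,y_d^3)$.
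Assume that $f(a)\equiv 0$ modulo $y^m$ in $\overline{S}$, where $m\geq 3$.
Writing $y$ as a linear combination of elements of $\fh(a)$, we find
$v\in y^m\overline{S}{}^{\,p}$ such that
\[
y\,f(a)\equiv \frac{\del f}{\del X}(a)\,v \quad\mbox{modulo } y^{2m}.
\]
By Taylor's formula, $f(a-v/y)$ vanishes modulo $y^{2m-2}$, and $2m-2>m$.
Iterating and passing to the limit, we modify $a$ by multiples of $y^2$ so
that $f(a)$ vanishes in $\overline{S}$.

After $d$ such steps, we have $f(a)=0$ in $S$. This defines a surjection
$\wh{A}\to S$ which induces an isomorphism modulo the $(r+1)$th powers of the
maximal ideals, and hence modulo $(z)$. Since $z$ is a regular sequence on
$S$, the kernel vanishes modulo $(z)$. So it is zero.
\end{proof}

\subsection{The limit of a sequence of singularities} \label{ss:limit}
Suppose that part a) fails for $d$ and $H$. Let $(S_i,\fn_i)$, $i\in\N$, be
pairwise non isomorphic singularities as in the statement. By
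Lemma~\ref{lemma:torelli}, each $H^j(H)$ is finite-dimensional and the length
of $\Omega^{d+1}_{S_i}$ is at most $\ell=\dim H^{-2}(H)$. Here and below,
differentials of complete rings are continuous differentials.

We pass to the limit using ultraproducts, as in \cite{DriesSchmidt84,
Schoutens10}. Fix a non principal ultrafilter $\cu$ on $\N$. `Almost all $i$'
means all $i$ in some member of $\cu$. We write $\up$ for ultraproducts, which
are formed degreewise in the case of graded objects. Let $K$ be the field
$\up k$.

If $S_i$ has embedding dimension $n$, then $\binom{n}{d+1}\leq\ell$. So almost
all $S_i$ have the same embedding dimension $n$. We present them as quotients
of $k[[x_1,\ldots,x_n]]$ and put
\[
S=\lim_N\ \up S_i/\fn_i^N.
\]
This is a quotient of $K[[x_1,\ldots,x_n]]$ of embedding dimension $n$. If
$\fn$ is its maximal ideal, we have $S/\fn^N=\up S_i/\fn_i^N$.

\begin{lemma} \label{lemma:limit}
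The $K$-algebra $S$ is an isolated Cohen--Macaulay singularity of dimension
$d$.
\end{lemma}

\begin{proof}
The module $\Omega^{d+1}_{S/K}\ten_S S/\fn^N$ depends only on $S/\fn^{N+1}$.
So it is the ultraproduct of the corresponding modules for the $S_i$ and has
length at most $\ell$. Hence $\Omega^{d+1}_{S/K}$ has finite length. This means
that at each non maximal prime $\fp$, the module $\Omega^1_{S/K}$ is generated
by $d$ elements. Its quotient $\Omega^1_{(S/\fp)/K}$ has rank $\dim S/\fp$.
Thus $\dim S\leq d$.

Choose polynomials $z_1,\ldots,z_d\in\fn$ and $r$ such that
$\fn^r\subset(z)$. For almost all $i$, they define elements of $\fn_i$ which
generate an ideal containing $\fn_i^r$. Since $S_i$ is Cohen--Macaulay of
dimension $d$, it is free over $k[[z]]$, of rank $e=\dim_K S/(z)$. Comparing
the lengths of the quotients by the powers of $(z)$, we see that a surjection
$K[[z]]^e\to S$ is bijective. So $S$ is Cohen--Macaulay of dimension $d$. By
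the Jacobian criterion, it is regular at all non maximal primes.
\end{proof}

\subsection{Models} \label{ss:models}
Let $A=K[X]/(f)$ be a model of $S$ over $K$, where $\fm$ is the ideal of the
origin and the first $n$ variables are the $x_j$. By representing the
coefficients of $f$ by sequences, we obtain $k$-algebras $A_i$ with maximal
ideals $\fm_i$.

Any finite set of elements of $K$ generates a $k$-subalgebra $B$.
Representing sequences define $k$-points $b_i$ of $\Spec(B)$ for almost all
$i$, and each dense open subset contains almost all $b_i$. Therefore, pure
dimension $d$, smoothness away from $\fm$ and any finite set of polynomial
identities pass from $A$ to almost all $A_i$. By generic flatness, so do
finite exact sequences of finitely generated modules. In particular,
\[
\wt{A}=\up A_i
\]
is flat over $A$, and we have $A/\fm^N=\wt{A}/\fm^N\wt{A}=\up A_i/\fm_i^N$ for
all $N$. The resulting map $\wt{A}\to S$ is surjective: a power series is the
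image of the sequence whose $i$th term is its truncation in degree $i$, formed
with the $i$th representatives of the coefficients.

The hypotheses of Lemma~\ref{lemma:determinacy} hold for $A$ with some $r$,
and hence for almost all $A_i$ with the same $r$. {\em From now on, $N$
denotes the corresponding integer.} The isomorphism of finite-dimensional
$K$-algebras $A/\fm^N\cong S/\fn^N$ gives isomorphisms
$A_i/\fm_i^N\cong S_i/\fn_i^N$ for almost all $i$. By the lemma, for almost
all $i$, the algebra $A_i$ is a model of $S_i$ and
\begin{equation} \label{eq:determined}
S_j/\fn_j^N\cong S_i/\fn_i^N \quad\mbox{implies}\quad S_j\cong S_i .
\end{equation}

\begin{lemma} \label{lemma:derivations}
Each $k$-derivation $\del$ of $K$ extends to a derivation of $S$.
\end{lemma}

\begin{proof}
Let $0\to T_i\to E_i\to C(\cs_i)\to 0$ be the sequence \eqref{eq:sequence}
associated with $A_i$. Its ultraproduct
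\[
0\to\wt{T}\to\wt{E}\to\wt{C}\to 0
\]
is an exact sequence of dg $A\ten\Lambda$-modules. The map $\wt{E}\to\wt{C}$
and the quasi-isomorphism $\wt{E}\to\up C(A_i)$ are morphisms of
$B_\infty$-algebras over $K$. Put $\gamma_0=\sum_j\tau_jx_j$, so that the
complex underlying $\wt{C}_{\gamma_0}$ is $\wt{C}[[\tau]]$.

\smallskip
{\em First step: the map $H^j(\wt{E}[[\tau]])\to H^j(\wt{C}[[\tau]])$ is
surjective for $j\geq 0$. For $j=0$, it identifies with the algebra morphism
$\wt{A}\to S$.}

We check the hypotheses of Lemma~\ref{lemma:completion}. The length of
$HH^j(\cs_i)$ does not depend on $i$. So $H^j(\wt{C})$ is killed by a power of
$\fm$. The $T_i$ have no cohomology in degrees $>d$. Hence, in a bounded range
of degrees, the cohomology of $\wt{T}\lten_A K$ can be computed from a finite
part of a resolution of $K$ by finitely generated free $A$-modules. This part
specializes to almost all $i$. So the cohomology is the ultraproduct of the
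$H^*(T_i\lten_{A_i}k)$. By Lemma~\ref{lemma:kernel}, it is free over
$K\ten\Lambda$ and vanishes in degrees $>d$. Thus,
Lemma~\ref{lemma:completion} applies.

Next, consider the natural maps of dg $A\ten\Lambda$-modules
\[
\up C(A_i)\longrightarrow C(A,\wt{A})\longleftarrow C(A)\ten_A\wt{A},
\]
where the cochains on $A$ are $K$-multilinear. Let $F$ be a resolution of $A$
by finitely generated free $A\ten_K A$-modules, with a comparison map to the
bar resolution. Any finite part of these data specializes to almost all $i$.
Since $\wt{A}$ is flat, all three complexes map compatibly and
quasi-isomorphically to $\Hom_{A\ten_K A}(F,\wt{A})$. So both maps are
quasi-isomorphisms. These complexes vanish in negative degrees, and we obtain
\[
H^j(\wt{E}[[\tau]])\cong M^j\ten_A\wt{A},\quad\mbox{where}\quad
M^j=H^j(C(A)[[\tau]]).
\]
The module $M^j$ is finitely generated and $M^0=A$. The map
$M^j\to M^j\ten_A\wt{A}$ becomes a quasi-isomorphism after tensoring with
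$\Kos$. So the derived completion of $M^j\ten_A\wt{A}$ is the module
$M^j\ten_A S$. By Lemma~\ref{lemma:completion}, the map in the claim is
$M^j\ten_A\wt{A}\to M^j\ten_A S$. It is surjective because $\wt{A}\to S$ is.

\smallskip
{\em Second step: each $2$-cocycle $\zeta$ of $\wt{C}[[\tau]]$ without
constant term is cohomologous to $\sum_j\tau_j\phi_j$ for certain
$\phi_j\in\wt{A}$.}

By the first step, the class of $\zeta$ lifts to $H^2(\wt{E}[[\tau]])$.
Represent the corresponding class of $(\up C(A_i))[[\tau]]$ by
$\mu+\sum_j\tau_j\phi_j$, where $\mu=(\mu_i)$ is a sequence of $2$-cochains
and $\phi_j\in\wt{A}$. The cocycle condition means that, for almost all $i$,
the cochain $\mu_i$ is a Hochschild cocycle with
$\mu_i(x_j,a)=\mu_i(a,x_j)$ for all $j$ and all $a\in A_i$. The
antisymmetrization of $\mu_i$ is a biderivation. It vanishes because the
$dx_j$ generate $\Omega^1_{A_i}$. So, by the Hochschild--Kostant--Rosenberg
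theorem, the class of $\mu_i$ vanishes at all smooth points and is killed by a
power of $\fm_i$.

Since $\zeta$ has no constant term, this class maps to zero in $HH^2(\cs_i)$
for almost all $i$. By Lemma~\ref{lemma:torelli}~b), the cochain $\mu$ is a
coboundary. After changing the $\phi_j$, we may therefore take $\mu=0$.

\smallskip
{\em Third step: construction of the extension.}

We may assume that $H$ is cofibrant for the model structure of
\cite{Hinich97}. Then there are quasi-isomorphisms of $B_\infty$-algebras
$H\to C(\cs_i)$. Put $H_K=H\ten_k K$. Since each $H^j(H)$ is
finite-dimensional, the composition
\[
H_K\to\up H\to\wt{C}
\]
is a quasi-isomorphism of $B_\infty$-algebras over $K$. By 1) and 2) of
\ref{ss:twists}, there are a Maurer--Cartan element $\gamma$ of $H_K$ and a
$K[\tau]$-linear quasi-isomorphism $g:(H_K)_\gamma\to\wt{C}_{\gamma_0}$. We
use $g$ to identify $H^0((H_K)_\gamma)$ with $S$.

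The ring automorphism $\sigma=1+\eps\del$ of $K[\eps]$ acts on
$H_K[\eps][[\tau]]$ through the coefficients. It respects the
$B_\infty$-structure, {\em because $H$ is defined over $k$}, and takes
$\gamma$ to $\gamma+\eps\del\gamma$. Thus, $\del\gamma$ is a $2$-cocycle of
$(H_K)_\gamma$ without constant term, and $\sigma$ induces a
$\sigma$-semilinear algebra isomorphism
\[
S[\eps]\iso H^0(H_K[\eps]_{\gamma+\eps\del\gamma}).
\]
We apply the second step to $\zeta=g(\del\gamma)$. Composing with $g$ and with
the isomorphism in 3) of \ref{ss:twists}, we obtain a $\sigma$-semilinear
algebra isomorphism
\[
s: S[\eps]\iso H^0(\wt{C}[\eps]_{\gamma_1}),\quad\mbox{where}\quad
\gamma_1=\sum_j\tau_j(x_j+\eps\phi_j).
\]
It is compatible with the maps to $S$ given by setting $\eps=0$.

The coefficients of $\gamma_1$ are central $0$-cochains. So the elements of
$A$ remain cocycles in $\wt{C}[\eps]_{\gamma_1}$ and their product is
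unchanged. This gives a $K$-linear multiplicative map $u$ from $A$ to the
target of $s$. Write
\[
s^{-1}(u(a))=a-\eps\nabla(a),\quad a\in A.
\]
Then $\nabla:A\to S$ is a derivation. The semilinearity of $s$ shows that it
extends $\del$. Finally, $\nabla$ extends to $S=\wh{A}$ by continuity.
\end{proof}

\subsection{End of the proof}
Each derivation $\nabla$ of $S$ preserves $\fn$. Indeed, suppose that
$\nabla(x)$ is a unit for some $x\in\fn$. By Zariski's Lemma~4 in
\cite{Zariski65}, we then have $S=S_0[[x]]$ for a complete local subring
$(S_0,\fn_0)$. The localization of $S$ at the non maximal prime $\fn_0S$ is
regular and faithfully flat over $S_0$. So $S_0$ and $S$ are regular, which is
absurd. Thus, by Lemma~\ref{lemma:derivations}, each $k$-derivation of $K$
extends to the finite-dimensional $K$-algebra $S/\fn^N$.

Let $m$ be its dimension and $V=\Hom_k(k^m\ten k^m,k^m)$. The structure
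constants of $S/\fn^N$ in some basis form a $K$-point $c$ of $V$. It is
represented by a sequence of structure constants $c_i$ of the algebras
$S_i/\fn_i^N$. Applying an extension of $\del$ to the multiplication table,
we find
\[
\del c\in\mathfrak{gl}_m(K)\cdot c
\]
for each $k$-derivation $\del$ of $K$.

Let $Y\subset V$ be the irreducible $k$-subvariety with generic point $c$. In
characteristic $0$, the vectors $\del c$ span the tangent space of $Y$ at $c$.
So the differential of the action map $GL_m\times Y\to V$ at $(1,c)$ has the
same image as that of the orbit map of $c$. By generic smoothness, the
dimension of the irreducible variety $\overline{GL_m\cdot Y}$ equals that of
the orbit of a general $k$-point of $Y$. Such an orbit is therefore dense and
open in $\overline{GL_m\cdot Y}$. Hence a dense open subset of $Y$ lies in a
single orbit.

This subset contains almost all $c_i$. So almost all the algebras
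$S_i/\fn_i^N$ are isomorphic to each other. By \eqref{eq:determined}, so are
almost all $S_i$. This contradicts our choice of the $S_i$. \qed

\section{Proof of Theorem~\ref{thm:example}}
\label{s:example}

Let $A=\bigoplus_{j\geq 0}H^0(X,\omega_X^{-j})$ and define $A'$ in the same
way from $X'$. Over $\overline{k}$, both become the third Veronese subring of
a polynomial ring in three variables. So they are Gorenstein of dimension $3$
and Gorenstein parameter $1$, have an isolated singularity, and are minimally
generated by $10$ elements of degree $1$. In particular, $A$ is the associated
graded ring of $R$, so that $R$ determines $X$. The Brauer classes of $X$ and
$X'$ are opposite and of order $3$. Hence $X$ is not isomorphic to $X'$ and
$R$ is not isomorphic to $R'$.

By Theorem~2.13 of \cite{Orlov09}, the graded singularity category of $A$ is
equivalent to
\[
\ca_X=\{M\in\cd^b(\operatorname{coh}X)\mid R\Gamma(X,M)=0\}.
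\]
Over $\overline{k}$, this category is generated by $\co(-2)$ and $\co(-1)$.
The surface $X$ carries a vector bundle $J$ which becomes $\co(-1)^3$ over
$\overline{k}$. So $J\oplus\bigwedge^2J$ is a tilting object of $\ca_X$. Let
$B$ be its endomorphism algebra.

The surface $X'$ parametrizes the lines in $X$. Let $F\subset X\times X'$ be
the incidence variety, with projections $p$ and $q$. Consider the functor
\[
\Phi=Rq_*\big(p^*(-)\ten\omega_{F/X'}^{-1}\big),
\]
which is defined over $k$. We claim that it induces an equivalence
$\ca_X\iso\ca_{X'}$. We may check this over $\overline{k}$. Then $X$ is the
variety of lines in a vector space $V$ of dimension $3$, the surface $X'$ is
that of planes, and $F=\mathbb{P}(P)$ for the tautological bundle $P$ of rank
$2$ on $X'$. We have $\omega_{F/X'}^{-1}=p^*\co(2)\ten q^*\det P$ and
$\det P=\co(-1)$. It follows that
\[
\Phi(\co(-2))=\co(-1) \quad\mbox{and}\quad \Phi(\co(-1))=P^\vee(-1).
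\]
On the morphisms from $\co(-2)$ to $\co(-1)$, the functor induces the
canonical isomorphism $V^\vee\iso H^0(X',P^\vee)$. The two images form a
strong exceptional pair. They generate $\ca_{X'}$ by the Euler sequence
\[
0\to\co(-2)\to V^\vee\ten\co(-1)\to P^\vee(-1)\to 0.
\]
This proves the claim.

Thus, the graded singularity categories of $A$ and $A'$ both have a tilting
object with endomorphism algebra $B$. We now use the Morita theorem of
Hanihara--Iyama \cite{HaniharaIyama22}: if a connected graded isolated
Gorenstein singularity of dimension $d$ and Gorenstein parameter $1$ admits
such a tilting object, then its dg singularity category is equivalent to the
dg $(d-1)$-cluster category of $B$. (For the split surface, the underlying
triangle equivalence is due to Keller--Reiten \cite{KellerReiten08}.) Hence
$\sg_{dg}(A)$ and $\sg_{dg}(A')$ are Morita equivalent. As in
\ref{ss:sequence}, the same holds for $\sg_{dg}(R)$ and $\sg_{dg}(R')$. These
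dg categories are pretriangulated and their homotopy categories are idempotent
complete. So they are quasi-equivalent. \qed

\end{document}
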